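\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\textbf{Scalings, the Landau pole and the failure of Borel summability for $\phi^4$ in four dimensions.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that renormalized $\phi^4$ perturbation theory on $\R^4$ is not Borel summable in position space. In the massless theory with any number $N\geqslant1$ of components, the two-point function and the self-energy cannot both be summable at two different distances. This holds in every renormalization scheme and along every ray in the right half of the Borel plane, so lateral summation fails too. The two-point function alone is not summable as a distribution, even on test functions which are flat along the diagonal. In the massive one-component theory, the two-point distribution and its inverse are not both summable. The proofs use the renormalization group equation and the invertibility of the propagator. They need no information on the signs of the coefficients.
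\end{abstract}

\tableofcontents

\section*{Introduction.}

Consider the one-loop running coupling
$$\frac{g}{1-g\ell}=\sum_{k\geqslant1}g^k\ell^{k-1},\qquad \ell=\log p^2,\quad p\in\R^4 .$$
Its Borel transform in $g$ is $(p^2)^t$, which is harmless at fixed $p$. Now divide by $p^2$ and take the inverse Fourier transform, order by order. At $|x|=1$ the Borel transform becomes $c(t)/4\pi^2$, where
\begin{equation}\label{c}
c(t)=4^t\,\frac{\Gamma(1+t)}{\Gamma(1-t)}=4^t\,\frac{\sin\pi t}{\pi t}\,\Gamma(1+t)^2 .
\end{equation}
This function has no singularity in $\re t>0$, but it grows so fast that the Borel integral diverges along every ray of that half-plane. This is how the Landau pole appears in position space.

The example proves nothing about the full theory. The higher orders multiply $(p^2)^t$ by an unknown function of $t$, which might decay like $1/c(t)$. We shall show that such a decay cannot occur \emph{for the propagator and for its inverse at the same time}.

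The extension of Feynman amplitudes across diagonals \cite{Dang} constructs quantum field theory on a Riemannian manifold as a formal power series. The constructions in low dimension suggest three questions:
\begin{enumerate}
\item can the series be Borel summed in dimension four, as it can in dimensions two and three,
\item if the positive axis of the Borel plane is obstructed, can one sum along another ray,
\item can a good choice of renormalization improve the answer?
\end{enumerate}
We give negative answers, already on flat space. \textbf{Throughout the paper, $\theta$ is a fixed angle with $|\theta|<\pi/2$.}

\paragraph{Summability in a direction.}
Let $\Omega_\delta$ be the set of points of $\C$ at distance less than $\delta$ from the ray $e^{i\theta}\R_{\geqslant0}$.

\begin{defi}
A formal series $X=\sum_{k\geqslant0}X_kg^k$ is \emph{summable} (in the direction $\theta$) if its Borel transform $\B X(t)=\sum_{k\geqslant1}X_kt^{k-1}/(k-1)!$ converges near $0$ and extends holomorphically to some $\Omega_\delta$, with $|\B X(t)|\leqslant Ce^{R|t|}$ there. Its sum is $X_0+\int_0^{e^{i\theta}\infty}e^{-t/g}\B X(t)\,dt$, defined in the disc $\re(e^{i\theta}/g)>R$.
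\end{defi}

For $\theta=0$ this is Borel summability in the sense of Nevanlinna and Sokal \cite{Sokal}. Small angles $\theta\neq0$ give the lateral sums of resurgence theory.

\paragraph{The two-point functions.}
We consider the $O(N)$ model on $\R^4$, $N\geqslant1$, with interaction $16\pi^2g(\phi^2)^2/4!$. Let $S(x)=\langle\phi_1(x)\phi_1(0)\rangle$, and let $K$ be the one-particle irreducible two-point function. Both are formal series in $g$ whose coefficients are distributions, and
\begin{equation}\label{SK}
\widehat S(p)=\frac{Z(g,\ell)}{p^2},\qquad \widehat K(p)=\frac{p^2}{Z(g,\ell)},\qquad \ell=\log p^2 .
\end{equation}
Away from the origin, $-K$ is the self-energy.

For the massless theory we take the renormalization scale as unit and use only the following standard facts \cite{LZ,KSF}. One has $Z\in1+g\,\R[\ell][[g]]$ and
\begin{equation}\label{RG}
\partial_\ell Z=(D+\gamma)Z,\qquad D=b(g)\partial_g,
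\end{equation}
where $b=\sum_{i\geqslant0}b_ig^{i+2}$ is half the beta function and $\gamma=O(g^2)$. Let $a$ be the coefficient of $g^2\ell$ in $Z$. Then
\begin{equation}\label{values}
a=\frac{N+2}{36},\qquad b_0=\frac{N+8}{6},\qquad \kappa:=-\frac{b_1}{b_0^2}=\frac{6(3N+14)}{(N+8)^2}\in(0,2).
\end{equation}
For one component, $\kappa=34/27$. A \emph{change of scheme} substitutes a series $g+O(g^2)$ for $g$ and multiplies $Z$ by a series $1+O(g)$. These two series are arbitrary and need not be summable. The form of (\ref{RG}) and the numbers (\ref{values}) are the same in all schemes. Our main result is

\begin{thm}\label{main}
In the massless theory, in any scheme, let $0<|x_1|<|x_2|$. Then at least one of the four series
$$S(x_1),\quad S(x_2),\quad K(x_1),\quad K(x_2)$$
is not summable in the direction $\theta$.
\end{thm}

In particular one of them has zero radius of convergence. Two distances are needed: at a single point $x_1$, a change of scheme reduces $S(x_1)$ and $K(x_1)$ to their first nonzero terms.

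The second theorem concerns the Schwinger function alone. Let $\mathcal I$ be the Fr\'echet space of smooth functions on $\R^4$ which are supported in the closed unit ball and vanish to infinite order at $0$. For $f\in\mathcal I$, the series $S(f)$ depends only on the restriction of $S$ to $\R^4\setminus\{0\}$. No choice of extension across the diagonal affects it.

\begin{thm}\label{flat}
In the massless theory, in any scheme, $S(f)$ is not summable in the direction $\theta$ for any $f$ outside a meagre subset of $\mathcal I$.
\end{thm}

In the massive theory the coefficients of $S$ and $K$ decrease rapidly at infinity. They act on the Fr\'echet space $C_b^\infty(\R^4)$ of smooth functions whose derivatives of all orders are bounded.

\begin{thm}\label{massive}
Consider the massive one-component theory, renormalized at zero momentum. For every $f$ outside a meagre subset of $C_b^\infty(\R^4)$, at least one of $S(f)$ and $K(f)$ is not summable in the direction $\theta$.
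\end{thm}

\textbf{Remark}: These theorems do not say whether the Borel transforms fail by having singularities or by growing too fast. They do not decide summability at one fixed momentum, and they do not prove the existence of a renormalon. By Montel's theorem, Theorem \ref{main} also excludes uniform summability bounds for any family of massive or curved theories whose coefficients converge to the massless ones.

\paragraph{Related works.}
The smeared Schwinger functions of $\phi^4_2$ and $\phi^4_3$ are Borel summable \cite{EMS,MS}, and so are those of the asymptotically free Gross--Neveu model \cite{FMRS}. For $\phi^4_4$, de Calan and Rivasseau \cite{dCR} proved that the Borel transform converges near the origin; see \cite{MNRS,DFR} for the size of the disc and \cite{Kopper} for the dependence on momenta. Failure of summability has been expected since the work of Lautrup, 't Hooft and Parisi on renormalons \cite{Lautrup,tHooft,Parisi}. The obstacle to a proof is that the contribution of a chosen family of graphs could be cancelled by the others. The recent paper \cite{Ragin} records this as unresolved for one component, and shows that the Borel integral of the smeared geometric series above diverges. We know of no earlier proof of non-summability for the full one-component series. The triviality theorem \cite{ADC} concerns limits of lattice measures and does not apply to Borel sums.

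Several of our tools are borrowed. The use of the renormalization group to trade large momenta for complex couplings goes back to 't Hooft \cite{tHooft} and Khuri \cite{Khuri}. The link between the Landau singularity and the behaviour of the Borel transform at infinity is discussed by Caprini and Neubert \cite{CN}. The transform of Lemma \ref{sharp} is, up to normalization, that of Brown, Yaffe and Zhai \cite{BYZ}. Lemma \ref{normal} follows \'Ecalle's treatment of Abel's equation, see \cite{Sauzin}, and Lemma \ref{bounds} is a variant of the bounds of \cite{KM,Kopper}. The new step is that summability of both $S$ and $K$ produces a holomorphic function \emph{without zeros}, whose logarithm grows too slowly to be compatible with the renormalization group.

\section{The massless theory in position space.}

\subsection{Proof of Theorem \ref{main}.}

\paragraph{The Fourier transform.}
Set $q(t)=t(1+t)^2(2+t)$. For $x\neq0$ and $t$ near $0$, the inverse Fourier transforms of $(p^2)^{t-1}$ and $(p^2)^{t+1}$ are
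$$\frac{c(t)}{4\pi^2|x|^{2+2t}}\qquad\text{and}\qquad\frac{4\,q(t)c(t)}{\pi^2|x|^{6+2t}} .$$
Differentiating at $t=0$ gives
\begin{equation}\label{AB}
4\pi^2|x|^2S(x)=A(g,-\log|x|^2),\qquad \tfrac{\pi^2}{4}|x|^6K(x)=B(g,-\log|x|^2),
\end{equation}
where $A=c(\partial_\ell)Z$ and $B=q(\partial_\ell)c(\partial_\ell)Z^{-1}$. These are finite sums at each order in $g$. We have
$$A=1+O(g),\quad B=-2ag^2+O(g^3),\quad \partial_\ell A=(D+\gamma)A,\quad \partial_\ell B=(D-\gamma)B .$$

\paragraph{Two technical lemmas.}
Put $z=1/(b_0g)$. Since $b_0>0$, we may take Borel transforms with $1/z$ in place of $g$, and we do so in Sections 1 and 2. We call a scheme \emph{normal} if $\gamma=0$ and
$$D=-\frac{z}{z+\kappa}\,\partial_z=-\partial_w,\qquad w=z+\kappa\log z .$$
The following two lemmas are proved in \ref{proofs}.

\begin{lemm}\label{normal}
Let $A=1+O(g)$ and $P=P_2g^2+O(g^3)$, with $P_2\neq0$ constant, be elements of $\C[\ell][[g]]$ such that $\partial_\ell A=(D+\gamma)A$ and $\partial_\ell P=DP$. Suppose that both are summable at two different real values of $\ell$. Then there is a change to a normal scheme which sends summable series to summable series.
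\end{lemm}

For a formal series $X=\sum_{k\geqslant1}X_kz^{-k}$, define
\begin{equation}\label{defsharp}
X^\sharp(t)=\sum_{k\geqslant1}X_k\,\frac{k\,t^{k-1-\kappa t}}{\Gamma(k+1-\kappa t)}\ \in\ t^{-\kappa t}\,\C[[t]] .
\end{equation}
The map $X\mapsto X^\sharp$ is injective. We say that $X^\sharp$ is \emph{convergent} if $t^{\kappa t}X^\sharp$ is a convergent power series. Write $\Omega^+_\delta=\Omega_\delta\cap\{\re t>0\}$ and $(\psi_1*\psi_2)(t)=\int_0^t\psi_1(s)\psi_2(t-s)ds$.

\begin{lemm}\label{sharp}
In a normal scheme:
\begin{enumerate}
\item $(m(D)X)^\sharp=m(t)X^\sharp$ for every $m\in\C[[t]]$;
\item if $X^\sharp$ and $Y^\sharp$ are convergent, then $(XY)^\sharp=X^\sharp*Y^\sharp$ near $0$;
\item if $X$ is summable, then $X^\sharp$ is convergent and extends holomorphically to some $\Omega_\delta^+$, where for $|t|\geqslant\frac12$
$$|X^\sharp(t)|\leqslant\exp\big(\kappa\cos\theta\,|t|\log|t|+C|t|\big).$$
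\end{enumerate}
\end{lemm}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the four series are summable. By (\ref{AB}), $A$ and $B$ are summable at two values of $\ell$. Lemma \ref{normal} applies to $A$ and $P=AB$, so we may assume that the scheme is normal. From now on all series are evaluated at one of these two values of $\ell$.

\textbf{Step 1}, superexponential decay. In a normal scheme, $\partial_\ell$ acts on $Z$ and on $Z^{-1}$ as $D$. By Lemma \ref{sharp},
$$\zeta:=(Z-1)^\sharp=\frac{(A-1)^\sharp}{c},\qquad \eta:=(Z^{-1}-1)^\sharp=\frac{B^\sharp}{qc}.$$
Both are convergent, since $B^\sharp$ is divisible by $t$. Both extend meromorphically to some $\Omega_\delta^+$, with at most simple poles at the positive integers. On $\Omega_\delta^+$, Stirling's formula gives $\log|\Gamma(1+t)|=\cos\theta\,|t|\log|t|+O(1+|t|)$. Hence, by (\ref{c}), for $|t|\geqslant\frac12$,
\begin{equation}\label{decay}
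|\sin\pi t|\,\big(|\zeta(t)|+|\eta(t)|\big)\leqslant\exp\big(C|t|-\sigma|t|\log|t|\big),\qquad\sigma=(2-\kappa)\cos\theta .
\end{equation}
By (\ref{values}), $\sigma>0$.

Choose $\theta_0>0$ so small that the convex set
$$W=\{t\in\Omega_\delta^+:\ \theta<\arg t<\theta+\theta_0\}$$
contains no real point. The functions $\zeta,\eta$ are holomorphic in $W$ and bounded near $0$. The identity $ZZ^{-1}=1$, Lemma \ref{sharp} and analytic continuation give
\begin{equation}\label{conv}
\zeta+\eta+\zeta*\eta=0\quad\text{in }W .
\end{equation}

\textbf{Step 2}, an entire function without zeros. Let $\zeta_\theta$ be the limit, as $\theta'\downarrow\theta$, of the functions $s\mapsto e^{i\theta'}\zeta(e^{i\theta'}s)$ on $\R_{>0}$, extended by zero. The limit is taken in distributions on every interval $(-\infty,T)$. Define $\eta_\theta$ in the same way. For $\theta\neq0$ these are functions. For $\theta=0$ they may have singularities $(s-n+i0)^{-1}$. In both cases (\ref{decay}) and Cauchy's estimates give
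\begin{equation}\label{distbound}
|\langle\zeta_\theta,\varphi\rangle|+|\langle\eta_\theta,\varphi\rangle|\leqslant\sum_{n\geqslant1}C^nn^{-\sigma n}\|\varphi\|_{C^1([0,n])}.
\end{equation}
Convolution is continuous on distributions supported in $\R_{\geqslant0}$, so (\ref{conv}) holds for $\zeta_\theta,\eta_\theta$. By (\ref{distbound}), the Laplace transforms
$$F(v)=1+\langle\zeta_\theta,e^{-sv}\rangle,\qquad G(v)=1+\langle\eta_\theta,e^{-sv}\rangle$$
are entire, and
\begin{equation}\label{growth}
FG=1,\qquad |F(v)|+|G(v)|\leqslant(1+|v|)\exp\big(Ce^{|\re v|/\sigma}\big).
\end{equation}
Thus $F=e^H$ with $H$ entire and $\re H\leqslant C'e^{|v|/\sigma}$. By the Borel--Carath\'eodory inequality, $H$ and $H'$ are \textbf{of exponential type}.

\textbf{Step 3}, Paley--Wiener. By (\ref{growth}), $H'=F'G$ is polynomially bounded on the imaginary axis. By the Paley--Wiener--Schwartz theorem it is the Laplace transform of a distribution with compact support. But $F'G$ is the Laplace transform of
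$$-s\zeta_\theta-(s\zeta_\theta)*\eta_\theta .$$
Up to a constant factor, this is the boundary value on the ray $\arg t=\theta$ of the function $t\zeta+(t\zeta)*\eta$, which is holomorphic in $W$. A holomorphic function whose boundary value vanishes on an interval is zero \cite[Section 3.1]{Hormander}. Hence $H'=0$.

So $F$ is constant. Since $F(v)\to1$ as $v\to+\infty$, we get $\zeta_\theta=0$, then $\zeta=0$. Therefore $Z=1$ at the chosen value of $\ell$, and by (\ref{RG}) with $\gamma=0$ at every $\ell$. This contradicts $a\neq0$.
\end{proof}

\subsection{Proofs of the technical lemmas.}\label{proofs}

\paragraph{Operations on summable series.}
The set $\Omega_\delta$ is convex. If $\varepsilon=O(1/z)$ and $|\B\varepsilon|\leqslant Ce^{R|t|}$ on $\Omega_\delta$, then
\begin{equation}\label{powers}
|\B(\varepsilon^n)(t)|=|(\B\varepsilon)^{*n}(t)|\leqslant C^ne^{R|t|}\frac{|t|^{n-1}}{(n-1)!}.
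\end{equation}
Consequently products of summable series are summable, and their sums multiply. A convergent power series in finitely many summable series without constant term is summable. Multiplication by $z$ differentiates the Borel transform, so it also preserves summability.

Call $f=z+h+\varepsilon$, with $h\in\C$ and $\varepsilon=O(1/z)$, summable if $\varepsilon$ is. Taylor's formula gives
\begin{equation}\label{compose}
\B(X\circ f)=e^{-ht}\B X+\sum_{n\geqslant1}\frac1{n!}\,\B(\varepsilon^n)*\big((-t)^ne^{-ht}\B X\big).
\end{equation}
By Lagrange's formula, the inverse of $z+\varepsilon$ is $z+\varepsilon'$ with $\B\varepsilon'=-\sum_{n\geqslant1}t^{n-1}\B(\varepsilon^n)/n!$. By (\ref{powers}) both sums are exponentially bounded. So composition and inversion preserve summability.

\begin{proof}[Proof of Lemma \ref{normal}]
Let the two values be $\ell_1$ and $\ell_2=\ell_1-h$, with $h>0$. The operator $e^{-hD}$ is the substitution $z\mapsto f(z)$, where $f=z+h+\varepsilon$ and $\varepsilon=O(1/z)$. Every solution of $\partial_\ell X=DX$ satisfies $X(\ell_2)=X(\ell_1)\circ f$. This applies to a constant multiple $y=z+O(1)$ of $P^{-1/2}$. Hence $f=y(\ell_1)^{-1}\circ y(\ell_2)$ is summable.

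We claim that \emph{if $u=O(1/z)$ is a formal series and $\varphi=u\circ f-u$ is summable, then $u$ is summable}. By (\ref{compose}),
\begin{equation}\label{volterra}
\B u(t)=-\frac{\B\varphi(t)}{1-e^{-ht}}+\int_0^tV(t,s)\,\B u(s)\,ds,
\end{equation}
where
$$V(t,s)=\frac1{1-e^{-ht}}\sum_{n\geqslant1}\B(\varepsilon^n)(t-s)\,\frac{(-s)^ne^{-hs}}{n!}.$$
Since $\cos\theta>0$, for small $\delta$ we have on $\Omega_\delta$
$$|1-e^{-ht}|\geqslant C^{-1}\min(1,|t|),\qquad \frac{|s^ne^{-hs}|}{n!}\leqslant C^n\min(1,|s|).$$
With (\ref{powers}), this gives $|V(t,s)|\leqslant Ce^{C|t-s|}$ for $s\in[0,t]$. Moreover $\varphi=O(z^{-2})$, so the first term of (\ref{volterra}) is holomorphic at $0$. Iteration of the Volterra equation gives an exponentially bounded holomorphic solution on $\Omega_\delta$. Its Taylor series is $\B u$, because the integral operator raises the order in $t$ and the formal solution is unique. This proves the claim.

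Now $D=-(1-\kappa/z+O(z^{-2}))\partial_z$. There are therefore formal series $u=O(1/z)$ and $n=1+O(1/z)$ with
$$D(z+\kappa\log z+u)=-1,\qquad Dn=\gamma n .$$
Apply $e^{-hD}$ to $z+\kappa\log z+u$, and note that $X=nA$ solves $\partial_\ell X=DX$. We obtain
$$u\circ f-u=-\varepsilon-\kappa\log(f/z),\qquad (\log n)\circ f-\log n=\log A(\ell_2)-\log\big(A(\ell_1)\circ f\big).$$
By the claim, $u$ and $n$ are summable. Finally, solve $v+\kappa\log(1+v/z)=u$. By the analytic implicit function theorem, $v$ is a convergent power series in $u$ and $1/z$, so it is summable. The scheme with variable $z+v$ and two-point function $nZ$ is normal.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sharp}]
For $\re w$ large, $z$ is a holomorphic function of $w$ with $z\sim w$. Let us compute the inverse Laplace transform of $z^{-k}$ in the variable $w$. Integrate by parts, return to the variable $z$ and use Hankel's formula. For $0<t<1/\kappa$ we find
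$$\frac1{2\pi i}\int e^{tw}z^{-k}dw=\frac{k}{2\pi i\,t}\int e^{tz}z^{\kappa t-k-1}dz=\frac{k\,t^{k-1-\kappa t}}{\Gamma(k+1-\kappa t)} .$$
So for polynomials in $1/z$, the map $\sharp$ is the germ at $0$ of the inverse Laplace transform.

In particular $(DX)^\sharp=tX^\sharp$ for $X=z^{-k}/k+\kappa z^{-k-1}/(k+1)$, since $DX=z^{-k-1}$ is then a polynomial too. Every series without constant term is a formal sum of multiples of these $X$. This proves (1).

Likewise (2) holds for polynomials. The formula
$$(\psi_1*\psi_2)(t)=t\int_0^1\psi_1(st)\psi_2((1-s)t)\,ds$$
defines convolution term by term on formal power series in the two variables $t$ and $t\log t$, and adds their orders. Hence (2) holds as a formal identity for all $X,Y$. On convergent series this operation agrees with the convolution of functions, which proves (2).

For (3), $|X_k|\leqslant C^kk!$, so (\ref{defsharp}) converges for small $t$. There we have
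$$X^\sharp(t)=\frac{\Gamma(1+\kappa t)}{2\pi i\,t}\oint s\,\B X(s)\,(s-t)^{-1-\kappa t}\,ds .$$
The contour runs from $0$ along the segment $[0,t]$, circles $t$ positively and returns to $0$, while $\arg((s-t)/t)$ increases from $-\pi$ to $\pi$. On monomials this is the loop integral for Euler's beta function. If $\B X$ is exponentially bounded on $\Omega_{2\delta}$, the formula continues $X^\sharp$ to $\Omega_\delta^+$. For $|t|\geqslant\frac12$ we can take a circle of fixed radius. The integral is then $O(e^{C|t|})$, and Stirling's formula gives the bound.
\end{proof}

\section{Test functions flat along the diagonal.}

In this section we prove Theorem \ref{flat}. The following lemma is also used in the massive case.

\begin{lemm}\label{baire}
Let $E$ be a Fr\'echet space and $T$ a formal series with coefficients in $E'$. Suppose that $T(f)$ is summable for all $f$ in a non-meagre set. Then there are $\delta$, $R$ and a continuous seminorm such that, for every $f\in E$, the function $\B[T(f)]$ extends to $\Omega_\delta$ and is bounded there by $\|f\|e^{R|t|}$.
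\end{lemm}

\begin{proof}
Let $E_n$ be the set of $f$ for which $\B[T(f)]$ extends to $\Omega_{1/n}$ with the bound $ne^{n|t|}$. It is convex and symmetric, and it is closed by Montel's theorem. Some $E_n$ has an interior point, hence is a neighborhood of $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
If the theorem is false, Lemma \ref{baire} shows that $S(f)$ is summable for every $f\in\mathcal I$. For such $f$, set
$$M_f(t)=\frac1{4\pi^2}\int f(x)\,|x|^{-2-2t}dx .$$
This is an entire function of $t$. Choose $f_0\in\mathcal I$ with $M_{f_0}(0)=1$, and let
$$\widetilde A(g,\ell)=\frac1{4\pi^2}\int A(g,\ell-\log|x|^2)\,f_0(x)\,\frac{dx}{|x|^2}.$$
For $\ell\geqslant0$ this is the value of $S$ on the test function $e^\ell f_0(e^{\ell/2}x)\in\mathcal I$, so it is summable. It satisfies $\partial_\ell\widetilde A=(D+\gamma)\widetilde A$. The series
$$P(g,\ell)=\widetilde A(g,\ell+1)/\widetilde A(g,\ell)-1=ag^2+O(g^3)$$
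satisfies $\partial_\ell P=DP$. By Lemma \ref{normal} we may assume that the scheme is normal.

Now $A(\cdot,\ell)=e^{\ell D}A(\cdot,0)$. With $\alpha=(A(\cdot,0)-1)^\sharp$, Lemma \ref{sharp} gives
$$\big(S(f)-M_f(0)\big)^\sharp=\alpha(t)\,M_f(t).$$
Taking $f=f_0$ shows that $\alpha$ extends meromorphically along the ray $e^{i\theta}\R_{>0}$. It is not identically zero, since $a\neq0$. Choose points $t_j\to\infty$ on the ray which are neither zeros nor poles of $\alpha$. By Lemma \ref{sharp}(3),
$$\sup_j\,e^{-|t_j|^2}|\alpha(t_j)M_f(t_j)|<\infty\qquad\text{for every }f\in\mathcal I .$$
By the Banach--Steinhaus theorem there is an integer $m$, independent of $j$, such that $|M_f(t_j)|\leqslant C_j\|f\|_{C^m}$ on $\mathcal I$.

Fix $j$ with $2\re t_j-2>m$ and $f$ with $M_f(t_j)\neq0$. Replacing $f$ by $f(x/r)$, $r<1$, multiplies $|M_f(t_j)|$ by $r^{2-2\re t_j}$ and multiplies $\|f\|_{C^m}$ by at most $r^{-m}$. Letting $r\to0$ gives a contradiction.
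\end{proof}

\section{The massive theory.}

\subsection{The Landau ghost.}

Take $N=1$ and use the mass as unit. The renormalization conditions are $\widehat K=1+p^2+O(p^4)$, and the value $16\pi^2g$ for the four-point vertex at zero momentum. Let $T(p)$ be the connected two-point function with one insertion of $\frac12\int\phi^2$, normalized by $T(0)=1$. Write
$$\widehat S=\frac1{p^2+1}-\frac{\mathcal L_0(p)}{(p^2+1)^2},\qquad T=\frac{\mathcal L_1(p)}{(p^2+1)^2},\qquad \mathcal L_s=\sum_k\mathcal L_{s,k}\,g^k ,$$
and define $Z$ by (\ref{SK}). The Callan--Symanzik equation \cite{Lowenstein} replaces (\ref{RG}):
\begin{equation}\label{CS}
\partial_\ell Z=b\,\partial_gZ+\gamma Z+\alpha\,p^2T .
\end{equation}
Here $b=\sum_{i\geqslant 0} b_ig^{i+2}$, $\gamma=ag^2+O(g^3)$ and $\alpha=1+O(g)$ are formal series in $g$, with $b_0=\frac32$ and $a=\frac1{12}$. The coefficient of $g$ in $Z$ vanishes. We need the following estimate, which is proved in \ref{flow}.

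\begin{lemm}\label{bounds}
There is $C$ such that for $k\geqslant0$, $s\in\{0,1\}$, $j\leqslant2$ and $\rho=\max(1,|p|)$,
$$|\partial_p^j\mathcal L_{s,k}(p)|\leqslant C^{k+1}(k+1+\log\rho)^k\rho^{2-2s}.$$
\end{lemm}

\begin{thm}\label{ghost}
Suppose that for all $\ell\geqslant1$ the Borel transform of $Z(g,\ell)$ extends to a fixed $\Omega_\delta$, with the bound $e^{M\ell+R|t|}$. Then for every $R'\geqslant R+1$ and all sufficiently large $\ell$, the sum of $Z(g,\ell)$ has a zero in the disc $\re(e^{i\theta}/g)>R'$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{massive}]
If the theorem is false, Lemma \ref{baire} applies to both $S$ and $K$. Take $f=e^{ip\cdot x}$, whose seminorms are polynomially bounded in $p$. We find that $Z$ satisfies the hypothesis of Theorem \ref{ghost}, and that $Z^{-1}$ is summable in a disc independent of $\ell$. The product of the two sums is $1$. This contradicts Theorem \ref{ghost}.
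\end{proof}

\begin{proof}[Proof of Theorem \ref{ghost}]
Call a series $X=\sum X_k(\ell)g^k$ \emph{admissible} if $|X_k(\ell)|\leqslant C^{k+1}(k+\ell)^k$ for $\ell\geqslant1$. Up to order $n$, such a series is majorized by $C/(1-C(n+\ell)g)$. Hence products of admissible series are admissible. So are inverses and logarithms, when the constant term is bounded below by a positive number. By Lemma \ref{bounds}, $Z$ and $e^\ell p^2T$ are admissible.

\textbf{Step 1}, bounds on $b,\gamma,\alpha$. Write $T=1+T_1p^2+\dots$, where $T_1=-2+O(g)$. The first two orders of (\ref{CS}) at $p=0$ give
$$\gamma=1-\alpha,\qquad\alpha=-1/(1+T_1).$$
At order $g^2$, (\ref{CS}) gives $Z_2(\ell)\sim a\ell$ as $\ell\to\infty$. So we can fix a momentum where $Z_2\neq0$, and solve (\ref{CS}) for $b$ at that momentum. By Lemma \ref{bounds}, the coefficients of $g^k$ in $b,\gamma,\alpha$ are bounded by $C^{k+1}k^k$.

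The formal series $h=\log Z=\sum h_k(\ell)g^k$ is therefore admissible and satisfies
\begin{equation}\label{CSh}
\partial_\ell h=b\,\partial_gh+\gamma+E,\qquad\text{with }e^\ell E\text{ admissible.}
\end{equation}

\textbf{Step 2}, large momentum polynomials. Integrating (\ref{CSh}) order by order, we write $h=P+r$, where
$$P\in\R[\ell][[g]],\qquad\partial_\ell P=b\,\partial_gP+\gamma,\qquad r(\ell)=-\int_\ell^\infty(b\,\partial_gr+E)\,d\ell' .$$
The numbers $R_k=\sup_{\ell\geqslant1}e^{\ell/2}|r_k(\ell)|$ satisfy $R_k\leqslant(Ck)^{k+2}(1+\max_{j<k}R_j)$ for $k\geqslant1$. Hence $R_k\leqslant e^{Ck^3}$. For a suitable $C_1\geqslant1$ we get
\begin{equation}\label{rk}
|r_k(\ell)|\leqslant e^{-\ell/4}\qquad\text{when }\ell\geqslant\ell_k:=C_1k^3,\quad k\geqslant1 .
\end{equation}
We have $P_0=P_1=0$, and $P_k=\sum_{j=1}^kp_{k,j}\ell^{k-j}$ has degree less than $k$. By (\ref{rk}) and admissibility of $h$, $|P_k|\leqslant(C\ell_k)^k$ on $[\ell_k,2\ell_k]$. By Bernstein's inequality for the growth of a polynomial off an interval, the same bound holds on the circle $|\ell|=\ell_k$, with a larger $C$. Thus
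\begin{equation}\label{pkj}
|p_{k,j}|\leqslant C^k(C_1k^3)^j .
\end{equation}
The series $\varphi_j(y)=\sum_kp_{k,j}y^k$ therefore converge in a common disc.

Write $\varphi_j=y^j\psi_j$, so that $P=\sum_jg^j\psi_j(g\ell)$. With $\gamma=\sum\gamma_kg^k$, the equation for $P$ becomes
$$\psi_j'=\gamma_{j+1}+\sum_{i=0}^{j-1}b_i\big((j-i)\psi_{j-i}+y\psi_{j-i}'\big).$$
This is a triangular system of linear differential equations whose only finite singular point is $y_*=1/b_0$. Hence every $\varphi_j$ continues along every path avoiding $y_*$. Since $\psi_1(0)=0$, the first equation gives
\begin{equation}\label{phi1}
\varphi_1(y)=\frac{ay^2}{1-b_0y}.
\end{equation}

\textbf{Step 3}, the sum at small values of $y=g\ell$. Let $\mathcal Z_\ell(y)$ be the sum of $Z(\cdot,\ell)$ at $g=y/\ell$. It is holomorphic and $O(e^{M\ell})$ in the disc
$$\Delta_\ell=\{\re(e^{i\theta}/y)>R'/\ell\}.$$
These discs exhaust the half-plane $\Pi=\{\re(e^{i\theta}/y)>0\}$, and \textbf{$\Pi$ contains $y_*$}. Let $n=\lceil\ell\rceil$ and $Q_\ell(y)=\sum_{k<n}Z_k(\ell)(y/\ell)^k$. Repeated integration by parts in the Borel integral and Cauchy's estimates give
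$$|\mathcal Z_\ell(y)-Q_\ell(y)|\leqslant Ce^{M\ell}(Cn|y|/\ell)^n\quad\text{in }\Delta_\ell .$$
Fix $y_0>0$ small. Then the right side is $O(e^{-\ell})$ for $|y|\leqslant y_0$. By admissibility, $|Q_\ell-1|\leqslant\frac12$ for $|y|\leqslant2y_0$ and large $\ell$. The Taylor coefficients of $\log Q_\ell$ of order less than $n$ are $h_k(\ell)\ell^{-k}$. So on a fixed closed disc $U\subset\Pi\cap\{|y|<y_0\}$, the principal logarithm satisfies
$$\log\mathcal Z_\ell(y)=\sum_{k<n}h_k(\ell)(y/\ell)^k+O(2^{-\ell}).$$

For $y_0$ small, the $k$-th term is $O(2^{-k})$, so the terms with $k>\log^2\ell$ contribute less than any power of $1/\ell$. In the other terms we replace $h_k$ by $P_k$, using (\ref{rk}) and $h_0=O(e^{-\ell})$. By (\ref{pkj}), the monomials with $j>J$ contribute $O\big(\sum_k2^{-k}(C_1k^3/\ell)^{J+1}\big)$. Hence, for every $J$,
\begin{equation}\label{exp}
\log\mathcal Z_\ell=\sum_{j=1}^J\ell^{-j}\varphi_j+O(\ell^{-J-1})\qquad\text{on }U .
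\end{equation}

\textbf{Step 4}, going around the pole. Suppose that $\mathcal Z_\ell$ has no zero in $\Delta_\ell$ along some sequence $\ell\to\infty$. Then $\log\mathcal Z_\ell$ extends to a holomorphic function $H_\ell$ on $\Delta_\ell$, with $\re H_\ell\leqslant M\ell+C$. By the Borel--Carath\'eodory inequality, $H_\ell=O(\ell)$ on compact subsets of $\Pi$.

Let $V\supset U$ be a simply connected domain, relatively compact in $\Pi\setminus\{y_*\}$. The function $H_\ell-\sum_{j\leqslant J}\ell^{-j}\varphi_j$ is holomorphic and $O(\ell)$ on $V$. By (\ref{exp}) it is $O(\ell^{-J-1})$ on $U$. By the two constants theorem, on each compact subset of $V$ it is $O(\ell^{1-\omega(J+2)})$, where $\omega>0$ does not depend on $J$. Taking $J$ large, we see that $\ell H_\ell\to\varphi_1$ on that compact set.

Every point of $\Pi\setminus\{y_*\}$ lies in such a domain $V$, and $\varphi_1$ is single valued. So $\ell H_\ell\to\varphi_1$ uniformly on a small circle around $y_*$. The integral of $H_\ell$ over this circle is zero. By (\ref{phi1}), that of $\varphi_1$ is not. This contradiction proves the theorem.
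\end{proof}

\subsection{Proof of Lemma \ref{bounds}.}\label{flow}

\paragraph{The flow equation.}
Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. For $\Lambda\geqslant\frac12$ put
$$C^\Lambda(p)=\frac{1-\chi((p^2+1)/\Lambda^2)}{p^2+1},\qquad\dot C=\Lambda\partial_\Lambda C^\Lambda .$$
Then $C^{1/2}$ is the free propagator, and $|\partial^j\dot C|\leqslant C_j\Lambda^{-2-j}$. The support of $\dot C$ is contained in $\Lambda^2\leqslant p^2+1\leqslant4\Lambda^2$. In particular, for fixed $p$ it occupies only one octave of values of $\Lambda$.

Let $L_{n,l,s}(\Lambda;p_1,\dots,p_n)$, with $n\geqslant2$ even and $\sum p_i=0$, be the renormalized connected amputated function with propagator $C^\Lambda$, $l$ loops and $s\in\{0,1\}$ insertions of $\frac12\int\phi^2$. It is the coefficient of $g^k$, $k=n/2+l-1$, and $\mathcal L_{s,k}=L_{2,k,s}$ at $\Lambda=\frac12$. We use the following facts from \cite{KKS,KK}. These functions are smooth, $L_{2,0,0}=0$, and
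\begin{multline}\label{polchinski}
\Lambda\partial_\Lambda L_{n,l,s}=\frac12\int\frac{d^4q}{(2\pi)^4}\,\dot C(q)\,L_{n+2,l-1,s}(p,q,-q)\\
-\frac12\sum L_{n_1,l_1,s_1}(p_I,-p(I))\,\dot C(p(I))\,L_{n_2,l_2,s_2}(p_{I^c},p(I)).
\end{multline}
The sum is over $n_1+n_2=n+2$, $l_1+l_2=l$, $s_1+s_2=s$ and subsets $I\subset\{1,\dots,n\}$ with $n_1-1$ elements, and $p(I)=\sum_{i\in I}p_i$. The boundary conditions for a momentum derivative of order $j$ depend on its dimension $d=4-n-2s-j$:
\begin{itemize}
\item if $d<0$, it tends to zero as $\Lambda\to\infty$;
\item if $d\geqslant0$, it vanishes at $\Lambda=\frac12$ and zero momenta, except that $L_{4,0,0}=16\pi^2$ and $L_{2,0,1}=1$.
\end{itemize}

\paragraph{The induction.}
Let $|\partial^jL|$ be the supremum of the $j$-th derivatives in directions $v$ with $\sum v_i=0$ and $\sum|v_i|\leqslant1$. This class of directions is preserved when one passes to the arguments on the right of (\ref{polchinski}). Put $\rho=\max(2\Lambda,|p_1|,\dots,|p_n|)\geqslant1$. Let $\varpi=(\rho/2\Lambda)^2$ if $(n,s)=(2,0)$, and $\varpi=1$ otherwise.

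Fix an integer $m\geqslant1$ and consider only orders $k\leqslant m$, so that $l\leqslant m$ and $n\leqslant2m+2$. The right side of (\ref{polchinski}) involves no higher order. Let $c_{n,l,s}$ be the best constant such that, for $j\leqslant3$,
\begin{equation}\label{ind}
|\partial^jL_{n,l,s}|\leqslant c_{n,l,s}\,(n-1)!\;m^l\rho^{l/2m}\Lambda^d\,\varpi .
\end{equation}
We claim that, with $C$ independent of $m$,
\begin{equation}\label{rec}
c_{n,l,s}\leqslant C\Big(\epsilon_{n,l,s}+c_{n+2,l-1,s}+\sum c_{n_1,l_1,s_1}c_{n_2,l_2,s_2}\Big).
\end{equation}
Here $\epsilon=1$ for $(4,0,0)$ and $(2,0,1)$, $\epsilon=0$ otherwise, and the sum is over the indices only.

On the support of $\dot C$ all new momenta are at most $2\Lambda$. So $\rho$ does not increase on the right of (\ref{polchinski}), and the functions there have $\varpi=1$. After $j$ derivatives, the first term is at most
$$C\,c_{n+2,l-1,s}\,(n+1)!\;m^{l-1}\rho^{(l-1)/2m}\Lambda^d .$$
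There are $n!/((n_1-1)!(n_2-1)!)$ subsets $I$. Their total contribution, for given indices, is therefore at most
$$C\,c_{n_1,l_1,s_1}c_{n_2,l_2,s_2}\,n!\;m^l\rho^{l/2m}\Lambda^d ,$$
and each subset contributes on one octave only.

\emph{If $d<0$}, integrate from $\Lambda$ to $\infty$. At scale $\Lambda'\geqslant\Lambda$ the value of $\rho$ is multiplied by at most $\Lambda'/\Lambda$, and $l/2m\leqslant\frac12$. The integration thus gives a factor $(|d|-\frac12)^{-1}\leqslant10/n$. Since $n+1\leqslant5m$, we get (\ref{ind}) with the constant in (\ref{rec}). This case includes $j=3$.

\emph{If $d\geqslant0$}, then $n\leqslant4$, and we proceed by descending induction on $j$. At zero momenta, integrate from $\frac12$ to $\Lambda$. The first term acquires at most a factor $\log\rho\leqslant2m\rho^{1/2m}$, which (\ref{ind}) allows, and the second a bounded factor. For $\max|p_i|\leqslant2\Lambda$, use Taylor's formula and the bound already proved for $j+1$. For $\max|p_i|>2\Lambda$, integrate from the scale $\rho/2$, where the previous case applies, down to $\Lambda$. On this interval $\rho$ is constant and $\Lambda'^d\leqslant\Lambda^d\varpi$. Again the first term acquires a factor at most $\log\rho$, and the second a bounded factor. This proves (\ref{rec}).

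\paragraph{Solving the recursion.}
Grade the indices by the number of internal lines $\nu=n/2+2l-2+s$. In (\ref{rec}), the linear term has grade $\nu-1$, and the grades in each product add up to $\nu-1$. The induction is therefore well founded. Let $x_\nu$ be the sum of the $c_{n,l,s}$ of grade $\nu$. Then $x_0\leqslant C$ and
$$x_\nu\leqslant C\Big(x_{\nu-1}+\sum_{\nu_1+\nu_2=\nu-1}x_{\nu_1}x_{\nu_2}\Big).$$
Comparison with the Catalan numbers gives $x_\nu\leqslant C^{\nu+1}$, uniformly in $m$.

Finally take $n=2$, $l=k$ and $\Lambda=\frac12$, so that $\nu\leqslant2k$. Choose $m=k+1+\lfloor\log\rho\rfloor$. Then $\rho^{k/2m}\leqslant e^k$, and (\ref{ind}) is the bound of Lemma \ref{bounds}. \qed

\end{document}
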